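\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{statement}[theorem]{Statement}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mk}{{\mathbf m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\na}{\nabla_{\!\top}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Large Data Scattering for the Energy Critical Wave Equation on Schwarzschild and Slowly Rotating Kerr Black Holes}
\author{Claude}
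\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing energy critical wave equation
\[
 \Box_g u=u^5
\]
on black hole backgrounds, with large initial data. On the Schwarzschild space-time we prove that every solution of finite energy is global and scatters. No symmetry is assumed, and the space-time norm is bounded in terms of the energy. On the Kerr space-time with angular momentum $a$ we prove the same for all data of energy at most $E$ if $|a|\le\alpha(E)$, and for all axisymmetric data if $|a|$ is below an absolute constant. The proof combines a compactness procedure, in which a concentrating profile solves the flat equation, with a Morawetz estimate. Near the photon sphere this estimate controls only one derivative of the solution. We show that one derivative is enough to exclude concentration.
\end{abstract}

\section{Introduction}

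The subject of this paper is the following Cauchy problem outside a black hole:
\[
 \left\{\begin{array}{ll} \Box_g u=u^5, & (t,x)\in[0,\infty)\times\Omega;\\
 u(0,\cdot)=u_0\in\dot H^1(\Omega); &\\
 \partial_tu(0,\cdot)=u_1\in L^2(\Omega). &
 \end{array}\right.\qquad\hbox{(CP1)}
\]
Here $u$ is real valued and $g=g_a$ is the Kerr metric with angular momentum $a$. Its mass is normalized to $1$ by scaling, and $a=0$ gives the Schwarzschild metric. The time function $t$, defined in Subsection \ref{sec:not}, extends across the future event horizon. The domain is $\Omega=\{x\in\Rm^3:|x|>r_1\}$, where $r_1$ is a fixed radius slightly smaller than that of the horizon. The boundary $|x|=r_1$ is space-like, so no boundary condition is imposed. We measure a solution by the energy
\[
 E_\Omega(u,\partial_tu)=\int_\Omega\Big(\frac12|\nabla u|^2+\frac12|\partial_tu|^2+\frac16u^6\Big)dx .
\]
This quantity is not conserved. When $a\neq0$ even the energy associated with the Killing field $\partial_t$ fails to be positive.

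\subsection{Background}

\paragraph{Flat Space and its Perturbations} In Minkowski space, global well-posedness is due to Grillakis \cite{gr} and Shatah--Struwe \cite{ss}. Scattering and bounds in terms of the energy are due to Bahouri--Shatah \cite{bs} and Bahouri--G\'erard \cite{bg}. For variable coefficients, Ibrahim and Majdoub \cite{im} proved global existence, and Laurent \cite{la} developed the profile decomposition on compact manifolds. Large data scattering is known for certain perturbations of the flat metric (Looi--Tohaneanu \cite{lt}) and on hyperbolic space (Lawrie--Oh--Shahshahani \cite{los}). The first such result with trapped rays is recent: Lafontaine and Laurent \cite{ll} treat the exterior of two strictly convex obstacles.

\paragraph{Previous Results on Black Holes} A black hole has a horizon and a large set of trapped null geodesics. If it rotates, it can also amplify waves. For linear waves these difficulties are well understood, see for example \cite{bst,dr,mmtt,tt,ab,drs}. Global Strichartz estimates were proved by Marzuola, Metcalfe, Tataru and Tohaneanu \cite{mmtt} for $a=0$, and by Tohaneanu \cite{to} for small $|a|$. Both papers apply them to the quintic equation, and both assume that the energy is \emph{small}.

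The large data results known to us concern subcritical powers. They include global existence for the cubic equation on Kerr (Nicolas \cite{ni}), an integrated decay estimate on Schwarzschild (Blue--Soffer \cite{bso}), and pointwise decay on Schwarzschild for a range of powers below $5$ and smooth localized data (Mei--Wei--Yang \cite{mwy}). To our knowledge, large data scattering for (CP1) has remained open, even for $a=0$.

\paragraph{Shen's Work} Our starting point is the paper \cite{shen} on the equation $\partial_t^2u-\Delta u=\pm\phi(x)|u|^{4/(d-2)}u$. The coefficient destroys the scaling and translation symmetries used by Kenig and Merle \cite{km}. Shen handles this by letting each profile solve the limiting equation seen at its own scale and position. In particular, a concentrating profile solves the equation with frozen coefficients. In the defocusing case, whatever remains at the scale of the coefficient is removed by a Morawetz estimate. We divide the work in the same way, with the metric in the place of $\phi$.

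\subsection{Main Results}

Write $u[t]=(u(t),\partial_tu(t))$. Energy is lost through the inner boundary, so the linear flow on $\Omega$ cannot be run backwards. We therefore use the following definition.

\begin{definition}\label{def:scat}
A global solution $u$ of (CP1) scatters if $u\in L^5L^{10}([0,\infty)\times\Omega)$ and
\[
 \lim_{T\to\infty}\ \sup_{t\ge T}\|u[t]-u_T[t]\|_{\dot H^1\times L^2(\Omega)}=0,
\]
where $u_T$ solves the linear equation $\Box_gu_T=0$ with $u_T[T]=u[T]$.
\end{definition}

\paragraph{The Schwarzschild Case} Here there is no restriction on the data.

\begin{theorem}\label{thm:S}
There are a constant $C$ and a function $\beta:(0,\infty)\to(0,\infty)$ with the following property. Let $a=0$, and let $(u_0,u_1)\in\dot H^1\times L^2(\Omega)$ satisfy $E_\Omega(u_0,u_1)\le E$. Then (CP1) has a unique global solution, this solution scatters, and
\begin{equation}\label{main}
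 \sup_{t\ge0}E_\Omega(u[t])+\int_0^\infty\!\!\int_\Omega\frac{u^6}{|x|}\,dx\,dt\le CE,\qquad
 \|u\|_{L^5L^{10}([0,\infty)\times\Omega)}\le\beta(E).
\end{equation}
\end{theorem}

In Section \ref{sec:app} we deduce that $u$ converges to a single linear wave in the conserved energy norm of the exterior region.

\paragraph{The Kerr Case} The same conclusion holds if the black hole rotates slowly.

\begin{theorem}\label{thm:K}
There are $a_*>0$ and a function $\alpha:(0,\infty)\to(0,a_*]$ such that the conclusions of Theorem \ref{thm:S} hold for data with $E_\Omega(u_0,u_1)\le E$ in each of the following cases.
\begin{itemize}
 \item[(i)] $|a|\le\alpha(E)$.
 \item[(ii)] $|a|\le a_*$ and the data are axisymmetric.
\end{itemize}
\end{theorem}

\begin{remark}
For a fixed $a\ne0$ and non-axisymmetric data of arbitrary size we obtain global existence (Corollary \ref{cor:global}), but not scattering. We do not know whether $\alpha$ can be taken independent of $E$.
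\end{remark}

\subsection{Idea of the Proof}

\paragraph{Compactness Procedure} On a space-time cylinder that is small compared with $\langle x\rangle$, the metric is almost constant. We bound the $L^5L^{10}$ norm on such a cylinder in terms of the energy alone. The proof is an induction on energy in the spirit of \cite{bo,km}, and as in \cite{shen} the profile solves the equation with frozen coefficients. This local step is close to \cite{im,la}. We include it because we need it uniformly over a class of time dependent metrics.

\paragraph{One Derivative is Enough} Trapping forces any Morawetz estimate to degenerate. Near the photon sphere ours controls only the radial derivative. Far away, only the angular derivatives come with the scale invariant weight $|x|^{-1}$. But a concentrating wave needs all three space derivatives. We show that if one of them is small on average over a cylinder, then the $L^6$ norm is small at \emph{every} time of the next cylinder. So the number of cylinders in which the solution concentrates is bounded. On these we use the local bound, and elsewhere the nonlinearity is a perturbation.

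\paragraph{The Morawetz Estimate} For $a=0$ we use the multiplier of \cite{mmtt} and the red-shift vector field of \cite{dr}, and check that the quintic term has a good sign. For $a\ne0$ the trapped radius depends on the frequency. Following the idea of \cite{tt}, we correct the multiplier by a Fourier multiplier of size $O(|a|)$. The resulting nonlinear error has no sign, but it carries the factor $|a|$, and a continuity argument absorbs it.

\subsection{Structure of this Paper}

Section 2 contains the notation and the results we quote. Section 3 studies nonlinear profiles, and Section 4 uses them to prove the local bound. The Morawetz estimate is proved in Section 5 and the main theorems in Section 6. Section 7 gives the application to the conserved energy norm.

\section{Preliminary Results}

\subsection{Notations}\label{sec:not}

\paragraph{The Metric} Let $\Sigma=r^2+a^2\cos^2\theta$ and $\Delta=r^2-2r+a^2$. In Boyer--Lindquist coordinates $(\hat t,r,\theta,\hat\varphi)$ the Kerr metric is given by
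\begin{gather}
 \Sigma\,g^{-1}(du,du)=\Delta u_r^2-\cR(du)+\cO(du),\label{kerr}\\
 \cR(du)=\frac{\big((r^2+a^2)u_{\hat t}+au_{\hat\varphi}\big)^2}{\Delta},\qquad
 \cO(du)=u_\theta^2+\Big(a\sin\theta\,u_{\hat t}+\frac{u_{\hat\varphi}}{\sin\theta}\Big)^2 .\nonumber
\end{gather}
Fix a smooth $\chi_H(r)\in[0,1]$ equal to $1$ for $r\le9/4$ and to $0$ for $r\ge5/2$. Define $t,\varphi$ by
\[
 dt=d\hat t+\chi_H\Big(\frac{r^2+a^2}{\Delta}-1\Big)dr,\qquad d\varphi=d\hat\varphi+\chi_H\frac a\Delta\,dr,
\]
with $(t,\varphi)=(\hat t,\hat\varphi)$ for $r\ge5/2$. These are coordinates of the type used in \cite{mmtt,tt,to}. Let $\Theta\in\mathbb S^2$ have angles $(\theta,\varphi)$, and put $x=r\Theta$.

For small $|a|$, the components of $g_a$ in the coordinates $(t,x)$ are smooth in $(a,x)$ for $r\ge1$ and independent of $t$. The slices $t=\mathrm{const}$ are uniformly space-like, the volume form is $\Sigma\,dt\,dr\,d\Theta$, and
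\begin{equation}\label{symbol}
 |\partial^kg_a|\le C_kr^{-k},\qquad |\partial^k(g_a-g_0)|\le C_k|a|\,r^{-2-k}.
\end{equation}
We modify $g_a$ in $r<3/2$, by interpolating its lapse, shift and spatial metric with the flat ones. This gives a smooth, stationary, axisymmetric metric on $\Rm\times\Rm^3$ with space-like slices. For $3/2\le R<2$ and small $|a|$, no future directed causal curve enters $\{r>R\}$. Hence the modification does not affect solutions in that region.

\paragraph{Norms} We write $\partial u=(\partial_tu,\nabla u)$, and $\na u$ is the part of $\nabla u$ tangent to the spheres. For $U\subseteq\Rm^3$, the energy $E_U$ is defined like $E_\Omega$, and
\[
 \|(u_0,u_1)\|_{H(U)}=\|\nabla u_0\|_{L^2(U)}+\|u_0\|_{L^6(U)}+\|u_1\|_{L^2(U)}.
\]
If $U$ is $\Rm^3$ or the exterior of a ball, this is equivalent to the $\dot H^1\times L^2$ norm, and Hardy's inequality $\|u/r\|_{L^2(U)}\le2\|u_r\|_{L^2(U)}$ holds. We omit $U$ when $U=\Rm^3$. The space-time norms are
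\[
 Y=L^5_tL^{10}_x,\qquad S=L^4_tL^{12}_x\cap L^\infty_tL^6_x .
\]
The $S$ norm controls the $L^pL^q$ norm whenever $1/p+3/q=1/2$ and $p\ge4$. In particular
\begin{equation}\label{holder}
 \|u^5\|_{L^1L^2}=\|u\|_Y^5\le\|u\|_{L^\infty L^6}\|u\|_{L^4L^{12}}^4 .
\end{equation}
A \emph{solution} is a distributional solution with $u[\cdot]$ continuous in $H$ and with finite $Y$ norm on compact time intervals.

\subsection{Local Theory}

Let $\mk$ be the Minkowski metric. For small $\eps$, let $\cG_\eps$ be the set of smooth metrics on $[-1,1]\times\Rm^3$ with $\|g-\mk\|_{C^2}\le\eps$.

\begin{proposition}[Strichartz estimates, see \cite{ta}]\label{prop:str}
Let $g\in\cG_\eps$ or $g=g_a$. For $t_0\in I\subseteq[-1,1]$ and a uniform constant $C$,
\[
 \sup_{t\in I}\|u[t]\|_H+\|u\|_{S(I)}\le C\big(\|u[t_0]\|_H+\|\Box_gu\|_{L^1L^2(I)}\big).
\]
\end{proposition}

The usual fixed point argument gives the following facts for $\Box_gu=u^5$. Solutions exist locally and are unique, also in backward cones. They can be continued as long as the $Y$ norm is finite. Smooth compactly supported data give smooth solutions. Small data satisfy $\|u\|_Y\le C\|u[t_0]\|_H$. Splitting the time interval gives the standard perturbation theory.

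\begin{lemma}[Perturbation theory]\label{lem:pert}
Let $\|\tilde u\|_{Y(I)}\le B$, and suppose that
\[
 d=\|\Box_g\tilde u-\tilde u^5\|_{L^1L^2(I)}+\|(u_0,u_1)-\tilde u[t_0]\|_H
\]
is small enough in terms of $B$. Then the solution with $u[t_0]=(u_0,u_1)$ exists on $I$, and
$\|u-\tilde u\|_{S(I)}+\sup_I\|u[t]-\tilde u[t]\|_H\le C(B)d$.
\end{lemma}

All these statements are scale invariant. So they also hold for a rescaled metric on the rescaled time interval, and for $g=\mk$ on $\Rm$.

\subsection{Known Global Results}

\begin{theorem}[\cite{gr,ss,bs,bg}]\label{thm:flat}
For any data in $H$, the solution of $\Box_\mk V=V^5$ is global and $\|V\|_{Y(\Rm)}<\infty$.
\end{theorem}

\begin{theorem}[\cite{mmtt} for $a=0$, \cite{to} for $a\neq0$]\label{thm:gstr}
There are $a_1>0$ and $C$ such that, for $|a|\le a_1$ and any interval $I=[t_0,t_1]$,
\[
 \sup_{t\in I}\|u[t]\|_{H(\Omega)}+\|u\|_{S(I\times\Omega)}\le C\big(\|u[t_0]\|_{H(\Omega)}+\|\Box_{g_a}u\|_{L^1L^2(I\times\Omega)}\big).
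\]
\end{theorem}

This is the estimate of those papers for the non-sharp pair $(4,12)$, together with Duhamel's formula. The proof for $a\neq0$ is a perturbation of the case $a=0$, and its constant is uniform in $a$. Theorem \ref{thm:S} uses only the case $a=0$.

\subsection{Technical Lemmas}

For a vector field $X$ and a function $q$, define the current
\[
 J_\mu[X,q]=\partial_\mu u\,Xu-X_\mu\Big(\frac12g^{-1}(du,du)+\frac16u^6\Big)+qu\,\partial_\mu u-\frac12u^2\partial_\mu q .
\]
A direct computation gives the following identity.

\begin{lemma}\label{lem:mult}
If $\Box_gu=u^5$, then $\dv J[X,q]$ equals
\begin{align*}
 K[X,q]={}&-\frac12(\mathcal L_Xg^{-1})(du,du)+\Big(q-\frac12\dv X\Big)g^{-1}(du,du)\\
 &-\frac12(\Box_gq)u^2+\Big(q-\frac16\dv X\Big)u^6 .
\end{align*}
\end{lemma}

If $X$ is future time-like and $q=0$, the flux of $J$ through a space-like hypersurface is positive. Taking $X=\partial_t$ gives, for $g\in\cG_\eps$,
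\begin{equation}\label{almost}
 E(u[t])\le(1+C\eps)E(u[t_0]).
\end{equation}
For $g=g_a$, the unit normal of the slices gives $E(u[t])\le Ce^{C|t|}E(u[0])$.

\begin{lemma}\label{lem:small}
Let $u$ be a solution on $I\subseteq[-1,1]$ with $\sup_I\|u[t]\|_H\le A$ and $\|u\|_{L^\infty L^6(I)}\le\eta$. If $\eta$ is small in terms of $A$, then $\|u\|_{Y(I)}^5\le CA^4\eta$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:str} and \eqref{holder}, $\|u\|_{L^4L^{12}}\le CA+C\eta\|u\|_{L^4L^{12}}^4$ on every compact subinterval. By continuity $\|u\|_{L^4L^{12}}\le2CA$. Now apply \eqref{holder} again.
\end{proof}

\section{Nonlinear Profiles}

Let $g_n\in\cG_{\eps_n}$ with $\eps_n\to0$, and let $\lambda_n>0$, $t_n\in[-1,1]$, $x_n\in\Rm^3$ be arbitrary. Let $\tilde g_n$ be the metric with components $g_n(t_n+\lambda_ns,x_n+\lambda_ny)$, defined for $s\in J_n=\lambda_n^{-1}([-1,1]-t_n)$. The map
\begin{equation}\label{resc}
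 u\longmapsto\lambda_n^{1/2}u(t_n+\lambda_ns,x_n+\lambda_ny)
\end{equation}
takes solutions for $g_n$ to solutions for $\tilde g_n$, and it preserves $E$ and the $Y$ norm. Whatever the size of $\lambda_n$, we have
\begin{equation}\label{close}
 \|\tilde g_n-\mk\|_{L^\infty}+\|\partial\tilde g_n\|_{L^1L^\infty(J_n\times\Rm^3)}\le C\eps_n .
\end{equation}

The first lemma uses the dilation multiplier, as in \cite{ss,bs}.

\begin{lemma}\label{lem:dil}
Let $v$ be a solution for $\tilde g_n$ whose data at $s=0$ are smooth, supported in $|y|\le R$, and of energy $E$. Then on its lifespan
\[
 \int_{\Rm^3}v(s,y)^6\,dy\le CE\Big(\frac{R}{R+|s|}+\eps_n\Big).
\]
\end{lemma}
\begin{proof}
Let $s\ge0$ and $\sigma=s+R$. Then $v(s)$ is supported in $|y|\le(1+C\eps_n)\sigma$. Take $X=\sigma\partial_s+y\cdot\nabla$ and $q=1$ in Lemma \ref{lem:mult}. This gives
\[
 K=\tfrac13v^6+O\big(\sigma|\partial\tilde g_n|(|\partial v|^2+v^6)\big).
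\]
Integrate over $[0,s]\times\Rm^3$ and use \eqref{almost}, \eqref{close} and Hardy's inequality. We obtain
\[
 \sigma E(v[s])+\int v_s\,(y\cdot\nabla v+v)\,dy\le CRE+C\eps_n\sigma E .
\]
With $r=|y|$ we have $y\cdot\nabla v+v=r(v_r+v/r)$ and $\|v_r+v/r\|_{L^2}=\|v_r\|_{L^2}$. So the integral is at least $-\frac12(1+C\eps_n)\sigma\|\partial v\|_{L^2}^2$, and the lemma follows. The case $s\le0$ is symmetric.
\end{proof}

\begin{lemma}[The profile solves the flat equation]\label{lem:prof}
Let $V$ and $v_n$ be the solutions for $\mk$ and $\tilde g_n$ with the same data $(V_0,V_1)\in H$ at $s=0$. For large $n$, the solution $v_n$ exists on $J_n$, and $\|v_n-V\|_{Y(J_n)}\to0$.
\end{lemma}
\begin{proof}
Suppose first that the data are smooth and compactly supported, and fix a large $T$. By \eqref{close}, $\Box_{\tilde g_n}V-V^5\to0$ in $L^1L^2(J_n\cap[-T,T])$. Lemma \ref{lem:pert} gives existence and convergence on this interval. On the part of the lifespan where $|s|\ge T$, Lemmas \ref{lem:dil} and \ref{lem:small} give
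\[
 \|v_n\|_Y^5\le C_V(T^{-1}+\eps_n)^{1/6}.
\]
Thus $v_n$ exists on $J_n$. Since $V\in Y(\Rm)$, we conclude by letting $n\to\infty$ and then $T\to\infty$.

General data are within $d$ of smooth compactly supported data. Denote the corresponding solutions by $V^d$ and $v_n^d$. For small $d$ and large $n$, Theorem \ref{thm:flat} and Lemma \ref{lem:pert} show that $v_n$ exists on $J_n$ and $\|V-V^d\|_Y+\|v_n-v_n^d\|_Y\le C_Vd$. Let $d\to0$.
\end{proof}

\begin{lemma}[Almost orthogonality]\label{lem:orth}
Let $w_n$ be solutions for $\tilde g_n$, bounded in $Y(J_n)$, with $w_n[0]\rightharpoonup0$ in $H$. Then $\|Vw_n\|_{L^{5/2}L^5(J_n)}\to0$ for every $V\in Y(\Rm)$.
\end{lemma}
\begin{proof}
By density we may take $V$ bounded and compactly supported. The $w_n$ are bounded in $L^\infty L^6$, so it suffices to prove that $\one_{J_n}w_n\to0$ in $L^2_{\rm loc}$. Pass to a subsequence along which the endpoints of $J_n$ converge, and let $J$ be the interior of the limiting interval. If $J$ is empty there is nothing to prove.

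Otherwise, $\partial w_n$ is bounded in $L^\infty L^2$. So a subsequence converges in $C_{\rm loc}(J\cup\{0\};L^2_{\rm loc})$ to some $w\in Y(J)$ with $\partial w\in L^\infty L^2$. Then $w_n^5\to w^5$ in $L^1_{\rm loc}$, and $\tilde g_n\to\mk$ uniformly. Passing to the limit in the weak form of the Cauchy problem, we find that $\Box_\mk w=w^5$ with zero data. Uniqueness in $Y$ gives $w=0$.
\end{proof}

\section{Compactness Procedure}

This section contains the two local results on which the proof rests. The first is a bound in terms of the energy.

\begin{proposition}\label{prop:local}
For each $A>0$ there are $\eps>0$ and $\beta_0(A)$ with the following property. If $g\in\cG_\eps$, $t_0\in[-1,1]$ and $\|u[t_0]\|_H\le A$, then the solution exists on $[-1,1]$ and
$\|u\|_{Y([-1,1])}\le\beta_0(A)\|u[t_0]\|_H$.
\end{proposition}

\subsection{Induction on Energy}

In view of the small data theory, it is enough to prove the following for every $E$.

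\begin{statement}[SC($E$)]
There are $\eps>0$ and $B<\infty$ such that, if $g\in\cG_\eps$, $t_0\in[-1,1]$ and $E(u[t_0])\le E$, then the solution exists on $[-1,1]$ and $\|u\|_{Y([-1,1])}\le B$.
\end{statement}

\begin{proof}[Proof of Proposition \ref{prop:local}]
SC($E$) holds for small $E$. Suppose that the supremum $E_c$ of the energies for which it holds is finite. By \eqref{almost} there are $g_n\in\cG_{1/n}$ and solutions $u_n$ on compact intervals $I_n\subseteq[-1,1]$ such that
\[
 \sup_{I_n}E(u_n[t])\le E_c+o(1),\qquad\|u_n\|_{Y(I_n)}\to\infty .
\]
By Lemma \ref{lem:small} there are $t_n\in I_n$ with $\liminf\|u_n(t_n)\|_{L^6}>0$.

A bounded sequence in $\dot H^1$ whose $L^6$ norms stay away from zero has a nonzero weak limit, after translations, dilations and passage to a subsequence \cite{ge}. Hence we can choose $\lambda_n,x_n$ so that the rescaled solutions $\tilde u_n$ given by \eqref{resc} satisfy
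\[
 \tilde u_n[0]\rightharpoonup(V_0,V_1)\ne0\quad\hbox{in }H.
\]
Let $V$ and $v_n$ be as in Lemma \ref{lem:prof}. Let $w_n$ be the solution for $\tilde g_n$ with data $\tilde u_n[0]-(V_0,V_1)$. By weak convergence and the Brezis--Lieb lemma,
\[
 E(w_n[0])=E(\tilde u_n[0])-E(V_0,V_1)+o(1)\le E_c-\tfrac12E(V_0,V_1)
\]
for large $n$. By the definition of $E_c$, the solutions $w_n$ exist on $J_n$ and are bounded in $Y(J_n)$. Lemmas \ref{lem:prof} and \ref{lem:orth} now give
\[
 \|(v_n+w_n)^5-v_n^5-w_n^5\|_{L^1L^2}\le C\|v_nw_n\|_{L^{5/2}L^5}\big(\|v_n\|_Y^3+\|w_n\|_Y^3\big)\to0 .
\]
So $v_n+w_n$ is an approximate solution, bounded in $Y(J_n)$, with the same data as $\tilde u_n$. By Lemma \ref{lem:pert} the $\tilde u_n$ are bounded in $Y(J_n)$. This is a contradiction.
\end{proof}

\subsection{A Criterion for Non-concentration}

Let $R_1=\partial_1|\nabla|^{-1}$ be the first Riesz transform on $\Rm^3$. Note that $\|R_1\nabla u\|_{L^2}=\|\partial_1u\|_{L^2}$.

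\begin{proposition}\label{prop:one}
Given $A,\eta>0$, there is $\eps>0$ with the following property. If $g\in\cG_\eps$, $t_0\in[-1,1]$, $\|u[t_0]\|_H\le A$ and $\|R_1\partial u(t_0)\|_{L^2}\le\eps$, then $\|u\|_{L^\infty L^6([-1,1])}\le\eta$.
\end{proposition}
\begin{proof}
Let $\psi$ be the linear solution with the same data. After division by $g^{00}$ its equation reads
\[
 \psi_{tt}=2b^j\partial_j\psi_t+c^{jk}\partial_j\partial_k\psi+d^\mu\partial_\mu\psi,
 \qquad\|\nabla b\|_{L^\infty}+\|\nabla c\|_{L^\infty}+\|d\|_{L^\infty}\le C\eps .
\]
Calder\'on's commutator estimate \cite{ca} states that $\|[R_1,b]\partial_jf\|_{L^2}\le C\|\nabla b\|_{L^\infty}\|f\|_{L^2}$. It gives $\|\Box_gR_1\psi\|_{L^\infty L^2}\le C\eps A$. The energy estimate for $R_1\psi$ then yields
\[
 \|\partial_1\psi\|_{L^\infty L^2}\le C\eps(1+A).
\]
Scaling each variable separately in the Sobolev inequality gives $\|\psi\|_{L^6}\le C\prod_j\|\partial_j\psi\|_{L^2}^{1/3}$. Thus $\|\psi\|_{L^\infty L^6}\le C\eps^{1/3}(1+A)$, and $\|\psi\|_Y$ is also small by \eqref{holder}. Finally $\|u-\psi\|_S\le C\|u\|_Y^5$, so by continuity $\|u\|_Y\le2\|\psi\|_Y$. The claim follows.
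\end{proof}

\section{A Morawetz-type Estimate}

Let $\Omega_0=\{r>r_0\}$, where $r_0<2$ is chosen below. The radius in (CP1) is $r_1=(r_0+2)/2$. Define
\begin{align*}
 \cB(T)&=\int_0^T\!\!\int_{\Omega_0}\Big[\frac{u_r^2}{r^2}+\one_{|r-3|\ge\frac14}\Big(\frac{u_t^2}{r^2}+\frac{|\na u|^2}{r}\Big)+\frac{u^2}{r^4}+\frac{u^6}{r}\Big]dx\,dt,\\
 \cM(T)&=\sup_{0\le t\le T}E_{\Omega_0}(u[t])+\cB(T).
\end{align*}

\begin{proposition}\label{prop:mor}
There are $r_0\in(3/2,2)$, $a_*>0$ and $C_1\ge1$ such that, for $|a|\le a_*$, every smooth compactly supported solution on $[0,T]\times\Rm^3$ satisfies
\begin{equation}\label{mor}
 \cM(T)\le C_1E_{\Omega_0}(u[0])+C_1a^2\|u\|_{S([0,T]\times\Omega)}^{10}.
\end{equation}
If $u$ is axisymmetric, the last term can be omitted.
\end{proposition}

\subsection{The Schwarzschild Case}

In this subsection $a=0$ and $D=1-2/r$. Let $v=\hat t+r+2\log|r-2|$ be the advanced time. Let $Z$ be the vector field $D\partial_r$ of the coordinates $(\hat t,r)$. In the coordinates $(v,r)$ it equals $\partial_v+D\partial_r$, so it is smooth across the horizon. For a function $f(r)$ put $q_f=\frac{D}{2r^2}(r^2f)'$. Then $\dv(fZ)=2q_f+2f/r^2$, and Lemma \ref{lem:mult} gives
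\begin{equation}\label{Kf}
 K[fZ,q_f]=f'(Zu)^2+\frac{(r-3)f}{r^2}|\na u|^2-\frac12(\Box_g q_f)u^2+\frac13\Big(2q_f-\frac f{r^2}\Big)u^6 .
\end{equation}

\paragraph{The Radial Multiplier} As in \cite{mmtt}, let $h=(r-3)(r+2)+6\log(r-2)$ for $r>2$. This function is increasing and vanishes at $r=3$. For $f=h/r^2$ the function $q_f$ is
\[
 q_*=\frac{2r^2-5r+8}{2r^3}.
\]
All the coefficients in \eqref{Kf} then have a good sign:
\begin{align*}
 r^3f'&=r+18+\frac{12}{r-2}-12\log(r-2)\ge2,\\
 -r^6\,\Box_g q_*&=7r^2-44r+72>0,\\
 r^4\Big(2q_*-\frac f{r^2}\Big)&=2r^3-5r^2+8r-h\ge2r^3-6r^2+3r+24>0 .
\end{align*}
Here we used $12\log(r-2)\le r+16$ and $\log(r-2)\le r-3$.

Since $h$ is unbounded at the horizon, we truncate it. Let $\gamma$ be smooth and nondecreasing, with $\gamma(z)=z$ for $z\ge-1$ and $\gamma(z)=-2$ for $z\le-3$. For small $\nu>0$ we take from now on
\[
 f=\frac{\gamma(\nu h)}{\nu r^2}\quad(r>2),\qquad f=-\frac2{\nu r^2}\quad(r\le2).
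\]
Then $q_f=\gamma'(\nu h)q_*$ vanishes in a neighbourhood of $\{r\le2\}$. Define $r_\nu$ by $h(r_\nu)=-1/\nu$. Nothing has changed for $r\ge r_\nu$.

For $r\le r_\nu$ the function $r^2f$ is nondecreasing and at most $-1$. So the first, second and fourth coefficients in \eqref{Kf} remain bounded below there. For the third, the identity $Dh'=2r^2q_*$ gives
\[
 \Box_g q_f=\gamma'(\nu h)\,\Box_g q_*+O\big(\nu|\gamma''(\nu h)|+\nu^2|\gamma'''(\nu h)|\,h'\big).
\]
The error is supported in $[2,r_\nu]$, and its integral in $r$ is $O(\nu)$. Hence, for $r\ge3/2$,
\begin{equation}\label{K1}
 K[fZ,q_f]\ge c\Big[\frac{(Zu)^2}{r^2}+\frac{(r-3)^2}{r^3}|\na u|^2+\one_{r\ge r_\nu}\frac{u^2}{r^4}+\frac{u^6}r\Big]-e_\nu(r)u^2,
\end{equation}
where $e_\nu\ge0$ is supported in $[2,r_\nu]$ and $\int e_\nu\,dr\le C\nu$. The constants do not depend on $\nu$.

\paragraph{Two Corrections} The first is the red-shift vector field \cite{dr}. In the coordinates $(v,r)$ let
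\[
 N=\chi_H(r)\big(2(r-2)\partial_v-(r-1)\partial_r\big).
\]
In these coordinates $g^{-1}(du,du)=2u_vu_r+Du_r^2+|\na u|^2$. At $r=2$ we find
\[
 K[N,0]=\tfrac14u_r^2+u_ru_v+2u_v^2+\tfrac12|\na u|^2+\tfrac13u^6 .
\]
So there is $\rho\in(0,1/8)$ such that $K[N,0]\ge c(|\partial u|^2+u^6)$ for $|r-2|\le2\rho$.

The second correction recovers $u_t$. Let $\sigma=\chi_1(r)(r-3)^2r^{-4}$, where the smooth function $\chi_1\in[0,1]$ is $0$ for $r\le2+\rho$ and $1$ for $r\ge2+2\rho$. Then
\[
 K[0,-\sigma]=\sigma\big(D^{-1}u_t^2-D^{-1}(Zu)^2-|\na u|^2-u^6\big)+\tfrac12(\Box_g\sigma)u^2 .
\]
We now set
\[
 X=C_0\partial_t+fZ+\delta_2N,\qquad q=q_f-\delta_1\sigma .
\]
The Killing field $\partial_t$ does not contribute to $K$. Assume $r_\nu<2+\rho$. Fix $\delta_1$ so small that the negative terms of $\delta_1K[0,-\sigma]$ are absorbed by \eqref{K1}. All derivatives are then controlled on $2+2\rho\le r\le5/2$. Fix $\delta_2$ so small that $\delta_2K[N,0]$ is absorbed there. For $r\ge2-\rho$ we obtain, term by term,
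\begin{equation}\label{K2}
 K[X,q]\ge c\Big[\frac{u_r^2}{r^2}+\frac{(r-3)^2}{r^4}\big(u_t^2+r|\na u|^2\big)+\one_{r\ge\frac94}\frac{u^2}{r^4}+\frac{u^6}r\Big]-e_\nu u^2 .
\end{equation}
Here $u_r$ is again taken at fixed $t$, and $c$ is independent of $\nu$.

For $r_0\in[2-\rho,2]$ and fixed $(t,\Theta)$ we have
\begin{equation}\label{oneD}
 \sup_{r_0\le r\le4}u^2\le C\int_{r_0}^4\big(u_r^2+\one_{r\ge\frac94}u^2\big)dr .
\end{equation}
Fix $\nu$ small. After integration in $r$, \eqref{oneD} absorbs the term $e_\nu u^2$ and removes the indicator function from \eqref{K2}.

\paragraph{Boundary Terms} In the coordinates $(v,r)$ we have $g(X,X)=X^v(2X^r-DX^v)$, with
\[
 X^v=C_0+f+\delta_2N^v,\qquad 2X^r-DX^v=-D(C_0-f+\delta_2N^v)+2\delta_2N^r .
\]
For $r\ge2$ we have $N^v\ge0\ge N^r$, and $N^r=-1$ at $r=2$. So $X$ is uniformly future time-like on $r\ge2$ once $C_0>1+\sup|f|$.

The support of $q$ lies in a region $r\ge r'>2$, where $\partial_t$ is uniformly time-like. By Hardy's inequality, for large $C_0$ the flux of $C_0\partial_t$ through a slice dominates the terms containing $q$. Fix such a $C_0$. Then fix $r_0\in(2-\rho,2)$ so that $X$ is still time-like on $r_0\le r\le2$. We conclude:
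\begin{itemize}
 \item[(B1)] The flux of $J[X,q]$ through $\{t\}\times\Omega_0$ is comparable to $E_{\Omega_0}(u[t])$.
 \item[(B2)] The flux through the space-like boundary $r=r_0$ is nonnegative.
\end{itemize}
The divergence theorem and \eqref{K2} now prove \eqref{mor} for $a=0$.

\subsection{The Kerr Case}

We keep the same $X$ and $q$, written in the coordinates $(t,x)$. Properties (B1) and (B2) persist for small $|a|$. By \eqref{symbol}, the density $r^{-2}\Sigma K[X,q]$ differs from its value for $a=0$ by
\begin{equation}\label{err}
 O\big(|a|\,(r^{-3}|\partial u|^2+r^{-3}u^6+r^{-5}u^2)\big).
\end{equation}
This is absorbed by \eqref{K2} and \eqref{oneD}, except for the gradient term in the shell $|r-3|\le1/4$.

In the shell our coordinates are the Boyer--Lindquist ones, and $X=C_0\partial_t+b\,\partial_r$ with $b=fD$. Note that $b(3)=0$ and $b'(3)>0$. Let a prime denote $\partial_r$, and let $G(du)$ be the right side of \eqref{kerr}. For any function $\tilde q(r)$, Lemma \ref{lem:mult} gives
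\begin{align}
 \Sigma K[X,\tilde q]={}&\Big(\Delta b'-\frac12b\Delta'\Big)u_r^2+\frac12b\,\cR'(du)+\Big(\tilde q-\frac12b'\Big)G(du)\nonumber\\
 &-\frac12(\Delta\tilde q')'u^2+\Big(\Sigma\tilde q-\frac16(\Sigma b)'\Big)u^6 .\label{Kshell}
\end{align}
The function
\[
 w=q-\frac12b'=\frac{(r-3)f}{r^2}-\delta_1\sigma
\]
vanishes to second order at $r=3$. We remove it near that radius. Let $\kappa(r)=\kappa_0((r-3)/\delta)$, where $\delta\le1/16$ is small and $\kappa_0\in[0,1]$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use the multiplier $(X,\tilde q)$ with $\tilde q=q-\kappa w$. From here on $|a|$ is small compared with $\delta^2$, and constants do not depend on $\delta$.

The passage from $q$ to $\tilde q$ changes the flux through a slice by $O(\delta^2)E_{\Omega_0}$, and the coefficient of $u^6$ by $O(\delta^2)$. It changes the coefficient of $u^2$ by $O(1)$ on an interval of length $4\delta$. For small $\delta$ these changes are absorbed, the last one by \eqref{oneD}.

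Let $P(du)$ be the gradient part of \eqref{Kshell} for the original $q$. The gradient part for $\tilde q$ is
\[
 (1-\kappa)P(du)+\kappa\Big(\Delta b'-\frac12b\Delta'\Big)u_r^2+\frac12\kappa b\,\cR'(du).
\]
On the support of $1-\kappa$ in the shell, \eqref{K2} and \eqref{err} give $P(du)\ge cu_r^2+c\delta^2|\partial u|^2$. On the support of $\kappa$ we have $\Delta b'-\frac12b\Delta'\ge c$. Write $\iint$ for the integral over the shell and over $0\le t\le T$ with respect to $dt\,dr\,d\Theta$, and put
\[
 \cB_\delta(T)=\iint(1-\kappa)|\partial u|^2,\qquad I(T)=\iint\kappa b\,\cR'(du).
\]
The divergence theorem now yields
\begin{equation}\label{pre}
 c\big[E_{\Omega_0}(u[T])+\cB(T)+\delta^2\cB_\delta(T)\big]+\tfrac12I(T)\le CE_{\Omega_0}(u[0]).
\end{equation}

\subsection{The Trapping Term}

\begin{lemma}\label{lem:trap}
We have
\[
 I(T)\ge-C\delta^2\cM(T)-C|a|\Big(\cM(T)+\cB_\delta(T)+\cM(T)^{1/2}\|u\|_{S([0,T]\times\Omega)}^5\Big).
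\]
If $u$ is axisymmetric, the last term can be omitted.
\end{lemma}
\begin{proof}
We drop the argument $T$.

\emph{Step 1: cut-off in time.} The form $\kappa b\,\cR'$ has coefficients of size $O(\delta^2)$, so the case $T\le2$ is clear. Otherwise let $\zeta(t)\in[0,1]$ be a cut-off supported in $(0,T)$ and equal to $1$ on $[1,T-1]$, with bounded derivatives. Put $\Phi=\zeta u$. Replacing $u$ by $\Phi$ changes $I$ by $O(\delta^2\cM)$. In the shell,
\[
 \Sigma\,\Box_g\Phi=F=\Sigma\zeta u^5+F_1,\qquad\iint F_1^2\le C\cM .
\]
Let $U(r,\theta)$ be the Fourier transform of $\Phi$ in $(t,\varphi)$, at the frequency $(\xi,\ell)\in\Rm\times\mathbb Z$. It satisfies
\begin{equation}\label{ode}
 (\Delta U')'+\cR U-\cO U=\hat F,\qquad\cR=\frac{((r^2+a^2)\xi+a\ell)^2}{\Delta}.
\end{equation}
Here $\cO$ is the $r$-independent symmetric operator whose quadratic form has density $\cO[U]=|U_\theta|^2+(a\xi\sin\theta+\ell/\sin\theta)^2|U|^2$.

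Fix a smooth $\tilde\kappa(r)\in[0,1]$, supported in $|r-3|<1/4$ and equal to $1$ for $|r-3|\le1/8$. Multiply \eqref{ode} by $2\tilde\kappa\bar U'$ and by $\tilde\kappa\bar U$, and integrate with respect to $\sin\theta\,dr\,d\theta$. We get
\begin{align}
 \int\tilde\kappa\cR'|U|^2&=\int\Big[(\tilde\kappa\Delta'-\tilde\kappa'\Delta)|U'|^2+\tilde\kappa'\big(\cO[U]-\cR|U|^2\big)\Big]-2\re\int\tilde\kappa\hat F\bar U',\label{ida}\\
 \int\tilde\kappa\big(\cO[U]-\cR|U|^2\big)&\le\frac12\int(\Delta\tilde\kappa')'|U|^2-\re\int\tilde\kappa\hat F\bar U .\label{idb}
\end{align}

\emph{Step 2: a pointwise inequality.} We compute
\[
 \cR'=\frac{2((r^2+a^2)\xi+a\ell)}{\Delta^2}\Big[(r^3-3r^2+a^2r+a^2)\xi-a(r-1)\ell\Big].
\]
Suppose that $z=\ell/\xi\in[-20,20]$. Then in the shell $\cR'$ has the sign of $r-r_*(z)$, for a unique root $r_*(z)$. By the implicit function theorem, $r_*-3$ and its derivatives in $z$ are $O(|a|)$. Since $b$ is increasing near $3$,
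\[
 \big(b(r)-b(r_*(z))\big)\cR'\ge0\qquad\hbox{on the support of }\kappa .
\]
Suppose next that $|\ell|\ge10|\xi|$. For $a=0$ we have $b\cR'\ge0$, and $\cR\le28\xi^2$ in the shell. So for small $|a|$,
\[
 b\,\cR'\ge-C|a|\ell^2,\qquad\cO[U]-\cR|U|^2\ge\tfrac12\ell^2|U|^2 .
\]
Let $\chi_0\in[0,1]$ be smooth, equal to $1$ on $[-10,10]$ and supported in $(-20,20)$. Define
\[
 m_1(\xi,\ell)=\chi_0(z)\,b(r_*(z)),\qquad m_2(\xi,\ell)=1-\chi_0(z).
\]
Since $m_1=O(|a|)$ and $0\le\tilde\kappa-\kappa\le1-\kappa$, the two cases together give, in the shell,
\begin{equation}\label{point}
 \kappa b\,\cR'\ge m_1\tilde\kappa\cR'-C|a|\,m_2\tilde\kappa\,\ell^2-C|a|(1-\kappa)(\xi^2+\ell^2).
\end{equation}

The symbols $m_1,m_2$ are real, even, homogeneous of degree zero and smooth on $\Rm^2\setminus\{0\}$. Let $\mathsf M_1,\mathsf M_2$ be the corresponding Fourier multipliers in $(t,\varphi)$. By Mikhlin's theorem and transference to $\Rm\times\mathbb T$, they are bounded on $L^p$ for $1<p<\infty$, with norms $O(|a|)$ and $O(1)$ respectively.

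\emph{Step 3: summation.} Multiply \eqref{point} by $|U|^2$, integrate in all variables and use Plancherel's theorem. The last term contributes $O(|a|(\cB_\delta+\cM))$. By \eqref{idb}, the second term contributes at most $C|a|$ times
\[
 \iint\Phi^2+\Big|\iint\tilde\kappa F\,\mathsf M_2\Phi\Big|\le C\iint(u^2+u^6+F_1^2)\le C\cM .
\]
For the first term we use \eqref{ida}. As $\kappa=0$ on the support of $\tilde\kappa'$, it contributes
\[
 O\big(|a|(\cM+\cB_\delta)\big)-2\iint\tilde\kappa F\,\partial_r\mathsf M_1\Phi .
\]
The part of the last integral containing $F_1$ is $O(|a|\cM)$. In the remaining part we integrate by parts in $r$ and apply H\"older's inequality:
\begin{align*}
 \Big|\iint\tilde\kappa\Sigma\zeta u^5\,\partial_r\mathsf M_1\Phi\Big|
 &\le C\iint\big(|u|^5+u^4|u_r|\big)|\mathsf M_1\Phi|\\
 &\le C|a|\Big(\iint u^6+\|u_r\|_{L^\infty L^2}\|u\|_{L^{32/7}L^{32/3}}^4\|u\|_{L^8L^8}\Big).
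\end{align*}
The norms are taken over the shell, and the last two are controlled by the $S$ norm. This proves the inequality.

If $u$ is axisymmetric, then $\mathsf M_1\Phi=m_1(1,0)\Phi$. The last integral is then $\frac16m_1(1,0)\iint\tilde\kappa\Sigma\zeta^2\partial_r(u^6)=O(|a|\cM)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mor}]
Insert Lemma \ref{lem:trap} into \eqref{pre}, with $T$ replaced by any $T'\le T$, and take the supremum over $T'$. Fix $\delta$ small, and then $a_*$ small compared with $\delta^2$. We obtain
\[
 \cM(T)\le CE_{\Omega_0}(u[0])+C|a|\,\cM(T)^{1/2}\|u\|_{S([0,T]\times\Omega)}^5,
\]
without the last term in the axisymmetric case. This implies \eqref{mor}.
\end{proof}

We decrease $a_*$, if necessary, so that $a_*\le a_1$ and the horizon lies in $\Omega$.

\section{Global Space-time Bounds}

In this section $g=g_a$ with $|a|\le a_*$, and all constants are uniform in $a$.

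\subsection{Estimates on Small Cylinders}

Define
\[
 \mu(u)=\one_{r\le6}\,u_r^2+\one_{r\ge4}\,|\na u|^2+u^6 .
\]
The integral of $\mu(u)/r$ over $[0,T]\times\Omega_0$ is at most $C\cB(T)$.

\begin{lemma}\label{lem:cyl}
There is $\Lambda\ge2$ such that the following holds for all $A,\eta>0$, provided $\eps$ is small in terms of $A$ and $\eta$. Given $(t_0,x_0)$, let
\[
 \lambda=\eps\langle x_0\rangle,\qquad Q=[t_0,t_0+\lambda]\times B(x_0,\lambda),\qquad B^*=B(x_0,\Lambda\lambda).
\]
Let $u$ be a solution. Norms on $Q$ are taken within its lifespan.
\begin{itemize}
 \item[(a)] If $\|u[t_0]\|_{H(B^*)}\le A$, then $\|u\|_{Y(Q)}\le C(A)\|u[t_0]\|_{H(B^*)}$.
 \item[(b)] Suppose that $|x_0|\ge1$, that $\|u[t]\|_{H(B^*)}\le A$ for $t_0-\lambda\le t\le t_0$, and that
 \[
  \frac1\lambda\int_{t_0-\lambda}^{t_0}\int_{B^*}\mu(u)\,dx\,dt\le\eps^6 .
 \]
 Then $\|u\|_{L^\infty L^6(Q)}\le\eta$.
\end{itemize}
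\end{lemma}
\begin{proof}
Let $n_0$ be the lapse of $g$ at $x_0$. Choose a matrix $L$ and a vector $b_0$ so that, in the coordinates
\[
 t=t_0+\lambda s,\qquad x=x_0+\lambda(Ly+sb_0),
\]
the metric $\tilde g=(\lambda n_0)^{-2}g$ equals $\mk$ at the origin. The quantities $n_0^{\pm1}$, $L^{\pm1}$ and $b_0$ are uniformly bounded. After a rotation in $y$, the first column of $L$ is parallel to any prescribed unit vector $e$. The function $\tilde u=(\lambda n_0)^{1/2}u$ solves $\Box_{\tilde g}\tilde u=\tilde u^5$. The time slices are preserved, so the $H$, $Y$ and $L^\infty L^6$ norms change only by bounded factors.

There is an absolute constant $R$ such that $Q\subseteq\{0\le s\le1,\ |y|\le R\}$. Choose $\Lambda$ so that $|s|\le1$ and $|y|\le R+6$ imply $x\in B^*$. By \eqref{symbol}, $\tilde g-\mk=O(\eps)$ in $C^2$ on this set. We cut $\tilde g-\mk$ off outside $|y|\le R+5$ and obtain a metric in $\cG_{C\eps}$.

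Let $\chi(y)$ be a cut-off equal to $1$ for $|y|\le R+4$ and supported in $|y|\le R+5$, and put $v=\chi\tilde u$. The speed of propagation is at most $2$. So for any $s_0\in[-1,0]$ in the lifespan, the solution with data $v[s_0]$ agrees with $\tilde u$ on $Q$. Part (a) follows from Proposition \ref{prop:local}, with $s_0=0$.

For (b), take $e=x_0/|x_0|$ if $|x_0|\le5$, and $e\perp x_0$ otherwise. On $B^*$ we have $|e\cdot\nabla u|\le\mu(u)^{1/2}+C\eps|\nabla u|$. So on $[-1,0]\times\{|y|\le R+5\}$,
\begin{equation}\label{avg}
 \|\partial_1\tilde u\|_{L^2L^2}+\|\tilde u\|_{L^2L^2}+\|\tilde u\|_{L^6L^6}\le C(1+A)\eps .
\end{equation}
We need the corresponding bound for $R_1v_s$. Take $\zeta\in C_c^\infty(-1,0)$ with $\zeta\ge0$ and $\int\zeta=1$, and let $\Pi=R_1^*R_1$. Testing the equation against $\zeta\chi\,\Pi v$ gives
\[
 -\iint\sqrt{|\tilde g|}\,\tilde g^{\mu\nu}\partial_\nu\tilde u\,\partial_\mu(\zeta\chi\,\Pi v)\,dy\,ds
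 =\iint\sqrt{|\tilde g|}\,\tilde u^5\zeta\chi\,\Pi v\,dy\,ds .
\]
The right side is $O(\|\tilde u\|_{L^6L^6}^6)$, since $\Pi$ is bounded on $L^6$. On the left, the terms in which a derivative falls on $\zeta\chi$ are $O(A\|\tilde u\|_{L^2L^2})$. So is the error made in replacing $\chi\partial_\nu\tilde u$ by $\partial_\nu v$. Replacing $\tilde g$ by $\mk$ costs $O(\eps A^2)$. Therefore
\[
 \Big|\int\zeta(s)\big(\|R_1v_s\|_{L^2}^2-\|\partial_1v\|_{L^2}^2\big)ds\Big|\le C(A)\eps .
\]
Together with \eqref{avg}, this gives a time $s_0\in(-1,0)$ with $\|R_1\partial v(s_0)\|_{L^2}^2\le C(A)\eps$. Now apply Proposition \ref{prop:one} to the data $v[s_0]$.
\end{proof}

\paragraph{A Covering} Given a small $\eps$, choose a maximal family of points $x_j\in\Rm^3$ such that the balls $B(x_j,\lambda_j/4)$ are disjoint, where $\lambda_j=\eps\langle x_j\rangle$. The balls $B_j=B(x_j,\lambda_j)$ cover $\Rm^3$. The balls $B_j^*=B(x_j,\Lambda\lambda_j)$ have overlap bounded independently of $\eps$, and $\langle x\rangle\simeq\langle x_j\rangle$ on $B_j^*$. On each $B_j$, and likewise on each $B_j^*$,
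\begin{equation}\label{sob}
 \|u\|_{L^6}\le C\big(\|\nabla u\|_{L^2}+\lambda_j^{-1}\|u\|_{L^2}\big).
\end{equation}
With Hardy's inequality this gives, for $U=\Rm^3$ or $U=\Omega_0$,
\begin{equation}\label{sum}
 \sum_{B_j^*\subseteq U}\|u[t]\|_{H(B_j^*)}^2\le C\eps^{-2}E_U(u[t]).
\end{equation}

\begin{corollary}\label{cor:global}
For all data in $H(\Rm^3)$, the solution exists for all $t\ge0$.
\end{corollary}
\begin{proof}
Suppose that the lifespan ends at $T_+<\infty$. The energy is bounded on $[0,T_+)$. Choose $\eps<T_+$ accordingly, and apply Lemma \ref{lem:cyl}(a) at $t_0=T_+-\eps$ on each $B_j$. The cylinders cover $[t_0,T_+)\times\Rm^3$. Summing the norms $\|u^5\|_{L^1L^2}$ with the help of \eqref{sum}, we find $\|u\|_{Y([t_0,T_+))}<\infty$. This is a contradiction.
\end{proof}

\subsection{Counting the Concentration Events}

\begin{proposition}\label{prop:count}
For each $A$ there is $\beta_1(A)$ such that every global solution with $\cM(T)\le A$ satisfies $\|u\|_{S([0,T]\times\Omega)}\le\beta_1(A)$.
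\end{proposition}
\begin{proof}
We choose three small parameters in turn: $\eta=\eta(A)$, then $\eps=\eps(A,\eta)$, then $\delta\le\eps^6$. We use only those $j$ for which $B_j$ meets $\Omega$. For small $\eps$ they satisfy $B_j^*\subseteq\Omega_0$, so $\|u[t]\|_{H(B_j^*)}\le CA^{1/2}$ for $0\le t\le T$. We take $\eps$ small enough for Lemma \ref{lem:cyl} with this bound.

For integers $k\ge0$ with $k\lambda_j\le T$, let
\[
 Q_{jk}=\big([k\lambda_j,(k+1)\lambda_j]\cap[0,T]\big)\times B_j,\qquad
 W_{jk}=[(k-1)\lambda_j,(k+1)\lambda_j]\cap[0,T].
\]
The cylinders $Q_{jk}$ cover $[0,T]\times\Omega$. Call $Q_{jk}$ \emph{good} if $k\ge1$ and
\begin{equation}\label{good}
 \frac1{\lambda_j}\int_{W_{jk}}\int_{B_j^*}\mu(u)\,dx\,dt\le\delta .
\end{equation}
Let $\mathcal U$ be the union of the good cylinders, and let $\mathcal V$ be the rest of $[0,T]\times\Omega$.

\emph{Step 1: the set $\mathcal V$.} The sets $W_{jk}\times B_j^*$ have bounded overlap, and $\lambda_j\simeq\eps r$ on them. So at most $CA/(\eps\delta)$ cylinders with $k\ge1$ fail to be good. We apply Lemma \ref{lem:cyl}(a) to each of them. We also apply it to the cylinders with $k=0$, and sum these using \eqref{sum}. The result is
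\begin{equation}\label{bad}
 \|\one_{\mathcal V}u^5\|_{L^1L^2}\le B=B(A,\eps,\delta),
\end{equation}
with $B$ independent of $T$.

\emph{Step 2: the set $\mathcal U$.} Let $Q_{jk}$ be good, and let $t$ lie in its time interval. By Lemma \ref{lem:cyl}(b), $\|u(t)\|_{L^6(B_j)}\le\eta$.

On $W_{jk}\times B_j$, \eqref{good} and H\"older's inequality give $\|u\|_{L^2L^2}\le C\lambda_j^{3/2}\delta^{1/6}$. We also have $\|u_t\|_{L^2L^2}\le C(\lambda_jA)^{1/2}$. As $W_{jk}$ has length at least $\lambda_j$,
\[
 y_j^2:=\lambda_j^{-2}\|u(t)\|_{L^2(B_j)}^2\le C\big(\delta^{1/3}+A^{1/2}\delta^{1/6}\big)\le\eta^2\eps
\]
if $\delta$ is small enough. Now use \eqref{sob}, distinguishing which of its two terms is the larger. In both cases
\[
 \|u(t)\|_{L^6(B_j)}^6\le C\eta^4\big(\|\nabla u(t)\|_{L^2(B_j)}^2+\eps^2y_j^2\big).
\]
Here $\eps y_j\simeq\|u(t)/r\|_{L^2(B_j)}$. Summing over $j$ and using Hardy's inequality, we obtain
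\begin{equation}\label{goodL6}
 \|\one_{\mathcal U}u\|_{L^\infty L^6}^6\le C\eta^4A,
\end{equation}
with $C$ independent of $\eps$ and $\delta$.

\emph{Step 3: conclusion.} By \eqref{bad}, we can divide $[0,T]$ into at most $B+1$ intervals on each of which $\|\one_{\mathcal V}u^5\|_{L^1L^2}\le1$. Let $I$ be a subinterval of one of them. Theorem \ref{thm:gstr}, H\"older's inequality and \eqref{goodL6} give
\[
 \|u\|_{L^4L^{12}(I\times\Omega)}\le C(A^{1/2}+1)+C(\eta^4A)^{1/6}\|u\|_{L^4L^{12}(I\times\Omega)}^4 .
\]
If $\eta$ is small in terms of $A$ alone, a continuity argument gives $\|u\|_{L^4L^{12}(I\times\Omega)}\le2C(A^{1/2}+1)$. Summing over the intervals bounds the $L^4L^{12}$ norm. The $L^\infty L^6$ norm is bounded by the energy.
\end{proof}

\subsection{Proof of Theorems \ref{thm:S} and \ref{thm:K}}

Extend the data to $\Rm^3$ by reflection in the radial variable and a cut-off. This preserves axisymmetry, and by Hardy's inequality the extended data have energy less than $E'=CE$. By Corollary \ref{cor:global} the solution is global. Its restriction to $\Omega$ solves (CP1), and it is the only solution by Theorem \ref{thm:gstr}.

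By Lemma \ref{lem:pert}, solutions depend continuously on the data on bounded time intervals. So in proving \eqref{main} we may assume that the data are smooth and compactly supported, and axisymmetric in case (ii). Put $A=3C_1E'$.

If $a=0$, or if the data are axisymmetric, Proposition \ref{prop:mor} gives $\cM(T)\le A$ for all $T$. In case (i), choose $\alpha(E)\le a_*$ so that
\[
 \alpha(E)^2\beta_1(A)^{10}\le E'.
\]
If $\cM(T)\le A$, then Propositions \ref{prop:count} and \ref{prop:mor} improve this to $\cM(T)\le2A/3$. The function $\cM$ is continuous and $\cM(0)\le A/3$. So again $\cM(T)\le A$ for all $T$.

In every case Proposition \ref{prop:count} gives $\|u\|_{S([0,\infty)\times\Omega)}\le\beta_1(A)$, and \eqref{main} follows. Finally, for general data, Theorem \ref{thm:gstr} gives
\[
 \sup_{t\ge T}\|u[t]-u_T[t]\|_{H(\Omega)}\le C\|u\|_{Y([T,\infty)\times\Omega)}^5\to0\qquad\hbox{as }T\to\infty .
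\]
Thus $u$ scatters. \qed

\section{Application: Convergence to a Single Linear Wave}\label{sec:app}

Let $a=0$. The energy of a linear wave associated with the Killing field $\partial_t$, on the part of a slice outside the horizon, is comparable to
\[
 \|\psi[t]\|_*^2=\int_{r>2}\Big(\psi_t^2+\Big(1-\frac2r\Big)\psi_r^2+|\na\psi|^2\Big)dx .
\]
In this norm the family $u_T$ of Definition \ref{def:scat} can be replaced by one linear wave.

\begin{theorem}
Let $u$ be a solution as in Theorem \ref{thm:S}. There is a solution $\psi$ of $\Box_g\psi=0$ in $\{t\ge0,\ r>2\}$ such that $\sup_{t\ge0}\|\psi[t]\|_*<\infty$ and
\[
 \lim_{t\to\infty}\|u[t]-\psi[t]\|_*=0 .
\]
\end{theorem}
\begin{proof}
Let $F$ be smooth and compactly supported in $\{t>0,\ r>2\}$. Let $z$ be the solution of $\Box_gz=F$ that vanishes for large $t$. It is supported in the causal past of the support of $F$, which meets $\{t\ge0\}$ in a compact subset of $\{r>2\}$. So the energy identity for $\partial_t$ has no term on the horizon, and it gives
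\[
 \|z[t]\|_*\le C\|F\|_{L^1L^2([t,\infty)\times\{r>2\})}.
\]
By density, the map $F\mapsto z$ extends to all of $L^1L^2$ with the same bound. By Theorem \ref{thm:S} we may take $F=u^5$. Then $\psi=u-z$ has the required properties.
\end{proof}

\end{document}
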